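# Infinite thermal conductivity and anomalous sound damping in deterministic anharmonic chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hamiltonian chain of particles in $\mathbb R^d$, $d\ge2$, coupled by a smooth confining central potential, has infinite Green–Kubo thermal conductivity at every temperature and tension. Under nonzero tension, the conductivity cut off at time $t$ is at least of order $t^{1/3}$. For the scalar Fermi–Pasta–Ulam–Tsingou (FPUT) chain, we prove that the sum of conductivity and viscosity diverges. We also prove that, generically, its mean sound linewidth is at least of the Kardar–Parisi–Zhang (KPZ) order $k^{3/2}$. No noise is added, and no ergodicity, integrability or weak nonlinearity is assumed.

## 1. The problem and the results

### 1.1 The model

For $x\in\mathbb Z_N$ let $\xi_x=(r_x,p_x)\in\mathbb R^d\times\mathbb R^d$ be a bond vector and a momentum. The dynamics is
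$$\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=\nabla V(r_x)-\nabla V(r_{x-1}).$$
We assume that $V\in C^2$, that $V(r)/|r|\to\infty$, and that the Hessian of $V$ grows at most polynomially. If $d\ge2$, we also assume that $V$ depends only on $|r|$. Examples are $|r|^2/2+|r|^4/4$ and $(|r|^2-1)^2$, and for $d=1$ all stable quartic FPUT potentials.

Fix a temperature $T>0$ and a tension $\tau\in\mathbb R^d$. Under the Gibbs measure, the $\xi_x$ are independent with density proportional to $e^{-h/T}$, where
$$h=|p|^2/2+V(r)-\tau\cdot r .$$
The flow is global and preserves this measure, and functions of polynomial growth have all moments. We write $\mathcal L$ for the derivative along the flow, $A(t)$ for the evolution of an observable $A$, and $A_x$ for its translate by $x$.

Put $a_x=\nabla V(r_x)-\tau$. Then $\mathcal Lh_x=j_{x-1}-j_x$, where $j_x=-p_{x+1}\cdot a_x$. This is the energy current with its convective part removed. With $J=\sum_xj_x$, the Green–Kubo conductivity cut off at time $1/\lambda$ is
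$$\kappa_N(\lambda)=\frac1{NT^2}\int_0^\infty e^{-\lambda t}\,\mathbb E[J(t)J]\,dt .$$

If $d\ge2$, fix a unit vector $e\perp\tau$. If $d=1$, let $e=1$. Define the centered single-site variables
$$u=e\cdot p,\qquad b=e\cdot a,\qquad s=e\cdot(r-\mathbb Er)+\gamma(h-\mathbb Eh),\qquad w=b-c^2s .$$
Here $\gamma$ is chosen so that $\operatorname{Cov}(s,h)=0$, and $c=(T/\mathbb Es^2)^{1/2}$ is the sound speed. For $d\ge2$, reflection symmetry gives $\gamma=0$ and $s=e\cdot r$.

For $d=1$, $-w$ is the momentum current minus its projection on the conserved fields. With $W=\sum_xw_x$, the Green–Kubo viscosity is
$$\eta_N(\lambda)=\frac1{NT}\int_0^\infty e^{-\lambda t}\,\mathbb E[W(t)W]\,dt .$$

The spectral measures of $J/\sqrt N$ and $W/\sqrt N$ have bounded masses and second moments. We write $\kappa,\eta$ for the limits of $\kappa_N,\eta_N$ along any sequence $N\to\infty$ on which these measures converge.

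### 1.2 Previous results

Since the simulations of [11], momentum-conserving anharmonic chains have been expected to satisfy $\kappa(\lambda)\to\infty$ as $\lambda\downarrow0$; see [5, 12]. Nonrigorous theories [15, 19, 20] predict $\kappa\asymp\lambda^{-1/3}$ and sound linewidth $k^{3/2}$ for generic scalar chains. Chains in $\mathbb R^3$ are treated at that level in [2].

The best previous results that I know are the following.

- **Integrable chains.** The harmonic and Toda chains conduct ballistically, by Mazur's inequality [14] and their extra conservation laws.
- **Chains with noise.** Basile, Bernardin and Olla [3] proved divergence for the harmonic chain with conservative noise. For anharmonic potentials they obtained only upper bounds. Bernardin and Gonçalves [4] proved a lower bound $\lambda^{-1/4}$ for a related noisy model with exponential interactions.
- **Kinetic theory.** Lukkarinen and Spohn [13] proved anomalous decay for the linearized phonon Boltzmann equation.
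- **Quadratic charges.** Prosen [16] and Doyon [6] obtained finite lower bounds on transport coefficients. Doyon also derived superdiffusive exponents from unproved dynamical clustering assumptions. The rigorous bound in [1], for open spin chains, is likewise finite.

The divergence in [17] comes from the convective part of the current, which is removed here. The recent paper [9] describes rigorous results for deterministic anharmonic chains as largely out of reach.

### 1.3 New results

Constants $C,c_0,c_1>0$ depend only on $d,V,T,\tau$, as do the meanings of "small" and "large".

**Theorem 1 (infinite conductivity).** *Let $d\ge2$. For all small $\lambda$ and all $N\ge1/\lambda$,*
$$\kappa_N(\lambda)\ \ge\ \begin{cases}c_0\,\lambda^{-1/3},&\tau\ne0,\\[2pt] c_0\,\sqrt{\log(1/\lambda)},&\tau=0.\end{cases}$$

Thus the infinite-volume heat-current autocorrelation is never integrable. Under tension it cannot be $o(t^{-2/3})$.

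**Theorem 2 (scalar chains).** *Let $d=1$. For all small $\nu$, all $\lambda\le\nu^8$ and all $N\ge1/\lambda$,*
$$\kappa_N(\lambda)^2\,\bigl(1+\kappa_N(\nu)+\eta_N(\nu)\bigr)\ge c_0/\nu. \tag{1}$$
*Consequently, as $\lambda\downarrow0$:*

1. *$\kappa(\lambda)+\eta(\lambda)\to\infty$, and $\limsup\lambda^{1/17}(\kappa(\lambda)+\eta(\lambda))>0$;*
2. *$\kappa(\lambda)\to\infty$ whenever the Drude weight $\lim\lambda\eta(\lambda)$ vanishes.*

For $d=1$, the normalized right-moving sound mode is $\phi=(p-cs)/\sqrt{2T}$. For $q\in\frac{2\pi}N\mathbb Z$ put $\hat\phi(q)=N^{-1/2}\sum_xe^{-\mathrm iqx}\phi_x$. The dynamic structure factor is the probability measure defined by
$$\mathbb E\bigl[\hat\phi(q,t)\overline{\hat\phi(q,0)}\bigr]=\int e^{-\mathrm i\omega t}S_N(q,d\omega).$$
Its mean linewidth is
$$\Gamma_N(q)=\int|\omega-cq|\,S_N(q,d\omega).$$
Let $\bar\Gamma_N(k)$ be the average of $\Gamma_N(q)$ over $q\in[k,4k]$. Put
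$$g=\frac{c^2\,(c^2\,\mathbb Es^3-3\gamma T^2)}{2(2T)^{3/2}} .$$
Up to sign, this is the self-coupling $G^1_{11}$ of [19].

**Theorem 3 (KPZ lower bound).** *Let $d=1$ and $g\neq0$. There is an absolute constant $c_*>0$ such that, for all small $k$ and all $N\ge k^{-2}$,*
$$\bar\Gamma_N(k)\ge c_*\,|g|\,k^{3/2}.$$

The condition $g\ne0$ is generic. If $V(r)-\tau r$ has a unique nondegenerate minimum $r_0$ and $V$ is a polynomial, Laplace's method gives
$$g/\sqrt T\to-V'''(r_0)\big/\bigl(4\sqrt2\,V''(r_0)\bigr)\qquad(T\downarrow0).$$
Since $g$ is analytic in $(T,\tau)$, Theorem 3 applies to every quartic FPUT potential at almost every $(T,\tau)$.

**What is not proved.** For $d=1$, divergence of $\kappa$ alone remains conditional on the absence of a viscous Drude weight. I prove no upper bounds and nothing about chains attached to heat baths. The exponent in Theorem 3 is the predicted one, but it concerns the mean linewidth rather than the width at half maximum. The rates in Theorems 1 and 2 are not claimed to be sharp.

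### 1.4 The method

Seppäläinen [18] obtained the KPZ exponents of the log-gamma polymer from its family of stationary product measures. He perturbs the parameter by $L^{-1/2}$, the amount that becomes visible in a window of length $L$. The first-order effect cancels along the characteristic. The second-order effect is known exactly from the stationary family, and comparing it with the fluctuations selects the time scale $L^{3/2}$.

The proof of Theorem 3 applies a similar perturbation to the product Gibbs measures of the chain. The comparison in [18] uses monotone couplings, which a Hamiltonian flow lacks. Our proofs use two other tools.

- For Theorems 1 and 2, a quadratic function of the conserved fields is a test function in a resolvent inequality, in the spirit of [10, 14, 16]. For $d\ge2$, rotation invariance supplies an explicit correction that makes it nearly conserved.
- For Theorem 3, the perturbation is imaginary. Its density is then a Lipschitz function of the sound mode, and Lipschitz maps contract the $H^{1/2}$ seminorm in time.

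## 2. The test function

Integration by parts at one site gives
$$\mathbb E[aA]=T\,\mathbb E[\nabla_rA],\qquad \mathbb E[pA]=T\,\mathbb E[\nabla_pA]. \tag{2}$$
In particular $\mathbb E[bs]=T$. With $v_x=u_{x+1}-\gamma j_x$, the equations of motion give
$$\mathcal Lu_x=b_x-b_{x-1},\qquad \mathcal Ls_x=v_x-v_{x-1}. \tag{3}$$

**Lemma 4.** *Suppose that a real observable $Q$ satisfies*
$$|\mathbb E[JQ]|\ge NT^2/2,\qquad \operatorname{Var}Q\le CNL,\qquad \operatorname{Var}(\mathcal LQ)\le CN\delta^2/L.$$
*Then*
$$\kappa_N(\lambda)\ge \frac{c_0}{\lambda L+\delta^2/(\lambda L)}. \tag{4}$$

*Proof.* The flow acts unitarily on $L^2$. If $\mu_J$ is the spectral measure of $J$, then
$$NT^2\kappa_N(\lambda)=\int\frac{\lambda}{\lambda^2+\omega^2}\,\mu_J(d\omega).$$
Both $J$ and $\mathcal LQ$ are centered. Cauchy–Schwarz in the spectral representation gives
$$\mathbb E[JQ]^2\le NT^2\kappa_N(\lambda)\bigl(\lambda\operatorname{Var}Q+\lambda^{-1}\operatorname{Var}(\mathcal LQ)\bigr).\qquad\square$$

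A *form of degree $n$, width $L$ and size $\varepsilon$* is a sum of boundedly many expressions
$$\sum_{x_1,\dots,x_n}\beta(x_1,\dots,x_n)\,A^1_{x_1}\cdots A^n_{x_n}.$$
Here the $A^i$ are fixed centered single-site functions with all moments. The coefficients satisfy $|\beta|\le C\varepsilon$ and vanish unless the sites lie within distance $CL$ of one another. Sites may coincide. We use only $n=2,3$.

**Lemma 5.** *Such a form has variance at most $CN\varepsilon^2L^{n-1}$.*

*Proof.* Two monomials have zero covariance unless they share a site and every site in their combined list occurs at least twice. The combined list then has at most $n$ distinct sites, all within distance $CL$. There are at most $CNL^{n-1}$ such lists. $\square$

Fix a smooth even function $\zeta$ supported in $[-1,1]$, with $\zeta(0)=1$. For a large integer $L\le N/20$ put
$$K(i)=\zeta\Bigl(\frac{i-1/2}{L}\Bigr),\qquad D(i)=K(i+1)-K(i),\qquad G=\sum_{x,y}K(y-x)\,u_ys_x .$$
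Kernels on $\mathbb Z_N$ are evaluated at the representative nearest to $0$.

To see a resemblance to the perturbation in Section 1.4, suppose that $\zeta=\chi*\chi$ with $\chi$ even. Tilt the Gibbs density by $L^{-1/2}u$ and $L^{-1/2}s$ in a window of shape $\chi$ and length $L$. Then $G$ is the mixed second-order term, integrated over the position of the window.

In $\mathbb E[j_0u_ys_x]$ only $(x,y)=(0,1)$ contributes. Indeed, independence forces $\{x,y\}=\{0,1\}$, and the other order gives zero because $\mathbb E[au]=0$. By (2) and Lemma 5,
$$\mathbb E[JG]=-NT^2K(1),\qquad \operatorname{Var}G\le CNL, \tag{5}$$
and $K(1)\to1$ as $L\to\infty$.

By (3) and summation by parts,
$$\mathcal LG=-\sum_{x,y}D(y-x)\,b_ys_x+\sum_{x,y}D(y-x-1)\,u_y(u_{x+1}-\gamma j_x).$$
Since $K(1-i)=K(i)$, the kernel $D$ is odd. Hence the sums of $D(y-x)s_ys_x$ and of $D(y-x)u_yu_x$ vanish. With the notation
$$\mathcal B(A,B)=\sum_{x,y}D(y-x)A_yB_x,$$
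what remains is
$$\mathcal LG=-\mathcal B(w_0,s_0)+\gamma\,\mathcal B(j_0,u_1). \tag{6}$$
This has variance $O(N/L)$, so $G$ alone gives only a constant in (4). We need a correction that cancels (6).

## 3. Proof of Theorem 1 under tension

Let $d\ge2$, so that $\gamma=0$. The computations up to (8) also hold for $\tau=0$.

Choose a unit vector $\tilde e\perp e$ with $\tau=|\tau|\tilde e$. Put
$$\rho=\mathbb E[\tilde e\cdot r],\qquad \tilde u=\tilde e\cdot p,\qquad\tilde b=\tilde e\cdot a,\qquad \tilde s=\tilde e\cdot r-\rho .$$
Then $\mathcal L\tilde u_x=\tilde b_x-\tilde b_{x-1}$ and $\mathcal L\tilde s_x=\tilde u_{x+1}-\tilde u_x$.

The force $\nabla V(r)$ is parallel to $r$, so $(\rho+\tilde s)b=s(|\tau|+\tilde b)$. Equivalently,
$$\tilde bs-b\tilde s=\rho b-|\tau|s.$$
Multiply by $s$ and take expectations. The left side gives zero by (2), so $|\tau|=\rho c^2$. Hence $\rho\ne0$ exactly when $\tau\neq0$, and
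$$\tilde bs-b\tilde s=\rho\,w. \tag{7}$$

The left side of (7) is nearly a time derivative. The following computation is a local angular momentum balance, of the same type as the virial theorem and the identity in [21].

For an integer $\ell\ge1$, let $\alpha(i)=1+i/\ell$ for $-\ell\le i\le0$, and $\alpha(i)=0$ otherwise. Let $\Theta$ be a kernel, and let $(X,U)$ be either $(s,u)$ or $(\tilde s,\tilde u)$. Define
$$\Lambda=\sum_{x,y,z}\Theta(y-x)\,\alpha(z-y)\,X_x\,(\tilde u_zs_y-u_z\tilde s_y).$$
Differentiate the factors at $z$, $y$ and $x$, and in each case sum by parts in that index. This gives
$$\mathcal L\Lambda=\rho\sum_{x,y}\Theta(y-x)X_xw_y+R^1+R^2+R^3, \tag{8}$$
where
$$\begin{aligned}
R^1&=-\frac1\ell\sum_{x,y}\sum_{z=y-\ell}^{y-1}\Theta(y-x)\,X_x(\tilde b_zs_y-b_z\tilde s_y),\\
R^2&=\sum_{x,y}\sum_{z=y-\ell}^{y-1}\bigl[\Theta(y-1-x)\alpha(z-y+1)-\Theta(y-x)\alpha(z-y)\bigr]X_x(\tilde u_zu_y-u_z\tilde u_y),\\
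R^3&=\sum_{x,y,z}\bigl[\Theta(y-x+1)-\Theta(y-x)\bigr]\alpha(z-y)\,U_x(\tilde u_zs_y-u_z\tilde s_y).
\end{aligned}$$
The jump of $\alpha$ at $z=y$ enters twice. In the force terms it produces the first term of (8), by (7). In the momentum terms it multiplies $\tilde u_yu_y-u_y\tilde u_y=0$, which is why $z=y$ is absent from $R^2$.

Now let $\tau\ne0$. Take $\Theta=D$, $X=s$ and $\ell=L$, and set
$$Q=G+\Lambda/\rho .$$
By (6) and (8),
$$\mathcal LQ=(R^1+R^2+R^3)/\rho.$$
We have $|D|\le C/L$ and $|D(i+1)-D(i)|\le C/L^2$. Thus $\Lambda$ and $\mathcal LQ$ are forms of degree 3 and width $L$, of sizes $L^{-1}$ and $L^{-2}$ respectively. Lemma 5 and (5) give
$$\operatorname{Var}Q\le CNL,\qquad \operatorname{Var}(\mathcal LQ)\le CN/L^2 .$$

A monomial of $\Lambda$ can correlate with $j_0$ only if it contains both sites $0$ and $1$. Its third site must then also be $0$ or $1$. Hence $|\mathbb E[J\Lambda]|\le CN/L$.

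By (5), Lemma 4 applies with $\delta^2=1/L$. Taking $L=\lceil\lambda^{-2/3}\rceil$ gives $\kappa_N(\lambda)\ge c_0\lambda^{-1/3}$. $\square$

## 4. Approximate corrections

In the remaining cases, we approximate the currents in (6) by time derivatives. For centered observables put
$$\langle A,B\rangle_{\mathcal H}=\sum_x\mathbb E[AB_x],\qquad \|A\|_{\mathcal H}^2=\langle A,A\rangle_{\mathcal H}=\frac1N\,\mathbb E\Bigl(\sum_xA_x\Bigr)^2 .$$
Let $\mathbb E_m$ be conditional expectation given the sites within distance $m$ of $0$. We say that $A$ has range $m$ if $A=\mathbb E_mA$. In that case $\|A\|_{\mathcal H}\le C\sqrt m\,\|A\|_2$.

For integers $m,L\ge1$ define
$$|A|_m=\|A\|_4+\sup_{\ell\ge m}\ell^2\|A-\mathbb E_\ell A\|_4,$$
$$\mathcal N(A)^2=\|A\|_{\mathcal H}^2+\Bigl(\frac1{m^{3}}+\frac{m^3}L\Bigr)|A|_m^2 .$$

**Lemma 6.** *Let $A$ be centered, and let $B$ be a fixed centered function of $\xi_0,\xi_1$ with all moments. Then*
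$$\operatorname{Var}\mathcal B(A,B)\le CNL^{-1}\mathcal N(A)^2 .$$
*The same holds with $D$ replaced by any kernel that has $O(L)$ nonzero values, is $O(L^{-1})$, and has increments $O(L^{-2})$.*

*Proof.* First let $A$ have range $m$. The covariance of $A_yB_x$ and $A_{y'}B_{x'}$ equals
$$\mathbb E[A_yA_{y'}]\,\mathbb E[B_xB_{x'}]+\mathbb E[A_yB_{x'}]\,\mathbb E[B_xA_{y'}]$$
plus a fourth cumulant. The cumulant vanishes unless all four indices lie within distance $Cm$. Its total contribution is at most $CNm^3L^{-2}\|A\|_4^2$.

In the first product, replace the weight $D(y'-x')$ by $D(y-x)$. In the second, replace it by $D(x-y)$. For each of the $O(NL)$ relevant pairs $(x,y)$, there are $O(m^2)$ contributing pairs $(x',y')$, and the weight changes by $O(m/L^2)$. Since $|D(y-x)|\le C/L$, the total error is again at most $CNm^3L^{-2}\|A\|_4^2$.

What remains is
$$N\sum_iD(i)^2\,\|A\|_{\mathcal H}^2\|B\|_{\mathcal H}^2+N\sum_iD(i)D(-i)\,\langle A,B\rangle_{\mathcal H}^2 .$$
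By Cauchy–Schwarz,
$$\bigl(N^{-1}\operatorname{Var}\mathcal B(A,B)\bigr)^{1/2}\le CL^{-1/2}\|A\|_{\mathcal H}+Cm^{3/2}L^{-1}\|A\|_4. \tag{9}$$

For general $A$, let $m_i=2^im$ and use the finite decomposition
$$A=\mathbb E_mA+\sum_{i\ge1}(\mathbb E_{m_i}A-\mathbb E_{m_{i-1}}A).$$
The $i$th summand has range $m_i$. Its $L^4$ norm is at most $Cm_i^{-2}|A|_m$, so its $\mathcal H$ norm is at most $Cm_i^{-3/2}|A|_m$. In particular,
$$\|\mathbb E_mA\|_{\mathcal H}\le\|A\|_{\mathcal H}+Cm^{-3/2}|A|_m.$$
Apply (9) to each term and sum the geometric series. $\square$

**Proposition 7.** *Let $L\le N/20$ be large, and let $\delta\ge L^{-3/4}$. Let $f,f'$ be centered observables, continuously differentiable along the flow. Suppose that, for some $m$,*
$$\mathcal N(w_0-\mathcal Lf)+|\gamma|\,\mathcal N(j_0-\mathcal Lf')\le C\delta,\qquad \mathcal N(f)+\mathcal N(f')\le L^{1/4}.$$
*Then (4) holds.*

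*Proof.* Let $Q=G+\mathcal B(f,s_0)-\gamma\mathcal B(f',u_1)$. By Lemma 6, $\operatorname{Var}(Q-G)\le CNL^{-1/2}$. Since $\operatorname{Var}J\le CN$, the first two hypotheses of Lemma 4 follow from (5).

By (6),
$$\mathcal LQ=-\mathcal B(w_0-\mathcal Lf,s_0)+\gamma\mathcal B(j_0-\mathcal Lf',u_1)+\mathcal B(f,\mathcal Ls_0)-\gamma\mathcal B(f',\mathcal Lu_1).$$
The first two terms have variance at most $CN\delta^2/L$.

In the last two terms, use (3) and sum by parts in $x$. The resulting kernel $D(i)-D(i-1)$ is $L^{-1}$ times a kernel allowed in Lemma 6. These terms therefore have variance at most $CNL^{-5/2}\le CN\delta^2/L$. $\square$

## 5. Proof of Theorem 1 at zero tension

Now $\rho=0$, so the first term of (8) vanishes. We recover $w$ from $R^1$ and remove the other terms by averaging over scales.

In (8) take $X=\tilde s$. Let $\Theta(i)$ equal $1$ for $|i|\le2\ell$, vanish for $|i|\ge3\ell$, and be linear in between. Call the resulting observable $\Lambda_\ell$. Then $\mathcal L\Lambda_\ell=R^1+R^2+R^3$ has degree 3, width $\ell$ and size $1/\ell$.

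Let $P_\ell$ be its part with three distinct sites. Every other monomial has exactly two factors at the same site. Indeed, $z\ne y$ in $R^1$ and $R^2$, while $x\notin\{y,z\}$ in $R^3$.

Split the product of those two factors into its mean and a centered function. The centered parts add up to a form $P'_\ell$ of degree 2, width $\ell$ and size $1/\ell$. The means contribute as follows.

- In $R^2$ and $R^3$, the product is odd in momentum, so its mean is zero.
- In $R^1$, the terms with $x=z$ contribute $-T\sum_ys_y$, because $\mathbb E[\tilde s\tilde b]=T$ and $\mathbb E[\tilde sb]=0$.
- In $R^1$, the terms with $x=y$ contribute $\mathbb E\tilde s^2\sum_zb_z$, because $\mathbb E[\tilde ss]=0$.

By isotropy, $\mathbb E\tilde s^2=\mathbb Es^2=T/c^2$. Therefore
$$\mathcal L\Lambda_\ell=(T/c^2)\,W+P_\ell+P'_\ell. \tag{10}$$

Lemma 5 gives $\operatorname{Var}P'_\ell\le CN/\ell$. Monomials on three distinct sites are orthogonal unless their sets of sites agree. Since $P_\ell$ has $O(N\ell^2)$ monomials,
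$$|\mathbb E[P_\ell P_{\ell'}]|\le CN\ell/\ell'\qquad(\ell\le\ell').$$

Average (10) over $\ell=2,4,\dots,2^n$. Write
$$\frac{c^2}{nT}\sum_\ell\Lambda_\ell=\sum_yf_y,$$
where $f$ collects the terms with $y=0$. The preceding bounds give
$$\|w_0-\mathcal Lf\|_{\mathcal H}^2\le C/n .$$
The function $f$ is odd in momentum, hence centered. Both $f$ and $\mathcal Lf$ have range at most $C2^n$ and $L^4$ norm at most $C4^n$.

Choose
$$n=\lfloor\tfrac1{20}\log_2(1/\lambda)\rfloor,\qquad \delta=n^{-1/2},\qquad L=\lceil\delta/\lambda\rceil,\qquad m=\lceil L^{1/6}\rceil .$$
For small $\lambda$ we have $L\le N/20$, and $m$ exceeds the ranges above. Thus
$$\mathcal N(w_0-\mathcal Lf)^2\le C/n+C16^nL^{-1/2}\le C\delta^2,\qquad \mathcal N(f)^2\le C32^n\le L^{1/2}.$$
Proposition 7 with $f'=0$ gives $\kappa_N(\lambda)\ge c_0\sqrt n$. This completes the proof of Theorem 1. $\square$

## 6. Proof of Theorem 2

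Here we take time averages as corrections. We need a crude propagation bound, proved by the usual iteration argument (compare [8]).

**Lemma 8.** *Let $A\in\{w_0,j_0\}$, $t\ge1$ and $m=\lceil t^2\rceil$. Then $|A(t')|_m\le C$ for $0\le t'\le t$.*

*Proof.* Let $\ell\ge t^2$. We may assume $2\ell+1<N$, since otherwise $\mathbb E_\ell$ is the identity. Obtain $\xi'$ from $\xi$ by resampling the sites outside $[-\ell,\ell]$. By Jensen's inequality, it suffices to prove
$$\|A(\xi(t'))-A(\xi'(t'))\|_4\le C\ell^{-2}. \tag{11}$$

The supremum of $|\xi_x|$ over a unit time interval is at most its initial value plus the integral of $|\dot\xi_x|$. By stationarity, all its moments are bounded uniformly in $N$.

Fix a small $\varepsilon>0$. By a union bound, outside an event of probability $C\ell^{-16}$, both solutions are bounded by $\ell^\varepsilon$ at all sites $|x|\le\ell$ up to time $t$. By Hölder's inequality, the exceptional event contributes at most $C\ell^{-2}$ to (11).

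On the remaining event, if $\varepsilon$ is small enough, $A$ and the relevant components of the vector field have Lipschitz constants at most $C\ell^{1/4}$. Put $\Delta_i=\max_{|x|\le i}|\xi_x-\xi'_x|$. Then
$$\Delta_\ell\le2\ell^\varepsilon,\qquad \Delta_i(t')\le C\ell^{1/4}\int_0^{t'}\Delta_{i+1}\quad(i<\ell).$$
Iterating and using $t\le\sqrt\ell$ gives
$$\Delta_1\le2\ell^\varepsilon\,\frac{(C\ell^{3/4})^{\ell-1}}{(\ell-1)!}\le C\ell^{-3}.$$
This proves (11). $\square$

Let $t=1/\nu$ and $m=\lceil t^2\rceil$. Define
$$f=-\int_0^t(1-t'/t)\,w_0(t')\,dt',$$
and define $f'$ in the same way from $j_0$. Integration by parts gives
$$w_0-\mathcal Lf=\frac1t\int_0^tw_0(t')\,dt',$$
and likewise for $j_0$. Since
$$\Bigl|\frac1t\int_0^te^{\mathrm i\omega t'}dt'\Bigr|^2\le\frac{5\nu^2}{\nu^2+\omega^2},$$
the spectral theorem gives
$$\|w_0-\mathcal Lf\|_{\mathcal H}^2\le C\nu\,\eta_N(\nu),\qquad\|j_0-\mathcal Lf'\|_{\mathcal H}^2\le C\nu\,\kappa_N(\nu).$$

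Put $\delta^2=\nu(1+\kappa_N(\nu)+\eta_N(\nu))$, so that $\nu\le\delta^2\le C$. Let $L=\lceil c_1\delta/\lambda\rceil$, with $c_1$ small enough that $20L\le1/\lambda$. Since $\lambda\le\nu^8$,
$$L\ge c_1\nu^{-15/2},\qquad m^{-3}+m^3/L\le C\nu^{3/2}.$$

By Lemma 8, both time averages have $|\cdot|_m\le C$, and hence $\mathcal N\le C\delta$. By Lemma 8 and stationarity,
$$\mathcal N(f)+\mathcal N(f')\le Ct\le L^{1/4}.$$
Proposition 7 gives $\kappa_N(\lambda)\ge c_0/\delta$, which is (1).

Now pass to the limit in $N$. As $\nu\downarrow0$, the quantities $\nu\kappa(\nu)$ and $\nu\eta(\nu)$ converge to constant multiples of the spectral masses at $0$. If either limit is positive, the corresponding coefficient diverges. If both vanish, let $\lambda\downarrow0$ and then $\nu\downarrow0$ in (1) to get $\kappa(\lambda)\to\infty$. This proves statement 2 and the first half of statement 1.

Finally, suppose that $\kappa(\lambda)+\eta(\lambda)=o(\lambda^{-1/17})$. With $\lambda=\nu^8$, the left side of (1) would be $o(1/\nu)$, a contradiction. $\square$

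## 7. Proof of Theorem 3

**Step 1: an inequality for stationary flows.** Consider a measure-preserving flow with generator $\mathcal D$. For a real observable $A$ with spectral measure $\mu_A$, put
$$[A]^2=\int|\omega|\,\mu_A(d\omega)=\frac1\pi\int_0^\infty\frac{\|A(t)-A\|_2^2}{t^2}\,dt .$$
The first expression gives $|\mathbb E[(\mathcal DA)B]|\le[A][B]$. The second gives $[\cos B]\le[B]$, the classical contraction property of Dirichlet forms [7]. Hence
$$|\mathbb E[(\mathcal DA)\cos B]|\le[A]\,[B]. \tag{12}$$

**Step 2: the moving frame.** Add an independent uniform variable $\theta\in\mathbb R/N\mathbb Z$ with $\dot\theta=c$. The extended flow preserves the measure and has generator $\mathcal D=\mathcal L+c\,\partial_\theta$.

Fix real Schwartz functions $\chi,\psi$, with Fourier transforms supported in $1\le|q|\le4$, such that
$$\int\chi^2=1,\qquad\int\psi'\chi^2=1 .$$
Such functions exist. Take $\hat\chi\ge0$ even and supported in $1\le|q|\le2$. Then $\widehat{\chi^2}$ is not identically zero on $2<|q|<4$, so a suitable $\psi$ can be chosen.

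Let $L=1/k$ and define
$$\psi_L(x)=L^{-1/2}\sum_{i\in\mathbb Z}\psi\Bigl(\frac{x+iN}L\Bigr),\qquad Y_\psi=\sum_x\psi_L(x-\theta)\,\phi_x .$$
Define $\chi_L$ and $Y_\chi$ in the same way. By Poisson summation,
$$Y_\psi=\sqrt{L/N}\,\sum_q\hat\psi(-Lq)\,e^{\mathrm iq\theta}\hat\phi(q).$$
Averaging over $\theta$ removes the cross terms from its time correlation. Also $\Gamma_N(-q)=\Gamma_N(q)$. Therefore
$$[Y_\psi]^2=\frac LN\sum_q|\hat\psi(Lq)|^2\,\Gamma_N(q)\le C_*\bar\Gamma_N(k), \tag{13}$$
with an absolute constant $C_*$. The same bound holds for $Y_\chi$.

**Step 3: curvature of the sound current.** By (3), $\mathcal L\phi_x=I_{x-1}-I_x$, where
$$I_x=(2T)^{-1/2}\bigl(-a_x+c\,p_{x+1}+c\gamma\,p_{x+1}a_x\bigr).$$
For $Z=p-cs$, formula (2) gives
$$\mathbb E[aZ]=-cT,\qquad\mathbb E[pZ]=T,\qquad \mathbb E[aZ^2]=2c^2\gamma T^2,$$
$$\mathbb E[pZ^2]=-2c\gamma T^2,\qquad \mathbb EZ^3=-3c\gamma T^2-c^3\mathbb Es^3.$$
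It follows that
$$\mathbb E[I_0(\phi_0+\phi_1)]=c,\qquad \mathbb E[I_0(\phi_0+\phi_1)^2]-c\,\mathbb E\phi^3=2g. \tag{14}$$

**Step 4: the imaginary perturbation.** Fix $\theta$ and put $\varepsilon_x=\chi_L(x-\theta)$. All estimates below are uniform in $\theta$ and in $N\ge L^2$, as $L\to\infty$. We have
$$|\varepsilon_x|\le CL^{-1/2},\qquad|\varepsilon_{x+1}-\varepsilon_x|\le CL^{-3/2},\qquad\sum_x\varepsilon_x^2\to1 .$$
By independence, $\mathbb Ee^{\mathrm iY_\chi}\to e^{-1/2}$.

The complex expectation $\langle A\rangle=\mathbb E[Ae^{\mathrm iY_\chi}]/\mathbb Ee^{\mathrm iY_\chi}$ is a product over sites. Thus $\langle I_x\rangle$ is a smooth function of $(\varepsilon_x,\varepsilon_{x+1})$ that vanishes at the origin. Replacing $\varepsilon_{x+1}$ by $\varepsilon_x$ costs $O(L^{-3/2})$. Taylor expansion and (14) then give
$$\langle I_x\rangle=O(L^{-1/2}),\qquad\langle I_x-c\phi_x\rangle=-g\,\varepsilon_x^2+O(L^{-3/2}). \tag{15}$$
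The linear term cancels because the frame moves at the characteristic speed.

Summation by parts gives
$$\mathcal DY_\psi=\sum_x\psi_L'(x-\theta)(I_x-c\phi_x)+\sum_x\beta_xI_x,$$
where $\beta_x=\psi_L(x+1-\theta)-\psi_L(x-\theta)-\psi_L'(x-\theta)$. We have
$$\sum_x|\psi_L'(x-\theta)|\le CL^{-1/2},\qquad\sum_x|\beta_x|\le CL^{-3/2}.$$
By (15) and convergence of Riemann sums,
$$\langle\mathcal DY_\psi\rangle=-g\sum_x\psi_L'(x-\theta)\,\varepsilon_x^2+O(L^{-2})=-gL^{-3/2}(1+o(1)).$$

Multiply by $\mathbb Ee^{\mathrm iY_\chi}$, take real parts, and average over $\theta$. This gives
$$\mathbb E[(\mathcal DY_\psi)\cos Y_\chi]=-e^{-1/2}g\,k^{3/2}(1+o(1)).$$
By (12) and (13), for small $k$,
$$\tfrac12|g|\,k^{3/2}\le[Y_\psi]\,[Y_\chi]\le C_*\bar\Gamma_N(k).\qquad\square$$
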